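\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RRR}{\mathrm{R}}
\newcommand{\HHH}{\mathrm{H}}
\newcommand{\KKK}{\mathrm{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\miso}{m_{\mathrm{iso}}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\PP}{\mathscr{P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Riemannian Penrose inequality without asymptotic assumptions]{Riemannian Penrose Inequality for Multiple Black Holes\\ without Asymptotic Assumptions}
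\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Penrose inequality, isoperimetric mass, inverse mean curvature flow, conformal flow.}

\begin{document}

\begin{abstract}
We prove the Riemannian Penrose inequality for Huisken's isoperimetric mass on every complete, orientable, one--ended $3$--manifold with nonnegative scalar curvature and compact outermost minimal boundary. The inequality involves the total area of the horizon, which may be disconnected, and no condition is imposed on the metric at infinity. Equality holds only for the Schwarzschild exterior.
\end{abstract}

\maketitle

\section{A mass bound along the inverse mean curvature flow.}

The Riemannian Penrose inequality compares the total mass $m$ of a $3$--manifold $(M,g)$ of nonnegative scalar curvature with the area of its outermost minimal boundary,
\begin{equation}\label{eq:intro}
m\,\geq\,\sqrt{\frac{|\pa M|}{16\pi}}\,.
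\end{equation}
For the ADM mass of an asymptotically flat manifold, it is due to Huisken and Ilmanen~\cite{HI} when $\pa M$ is connected and to Bray~\cite{Bray} in general. Agostiniani, Mantegazza, Mazzieri and Oronzio~\cite{AMMO} obtained the connected case from a monotonicity formula for $p$--capacitary potentials. Bray's conformal flow has been carried to dimensions below eight~\cite{BL} and recently to all dimensions~\cite{BZ,OAI}, always on asymptotically flat manifolds.

In dimension three, the {\em isoperimetric mass} of Huisken~\cite{Hui} gives a meaning to~\eqref{eq:intro} without any chart at infinity. Benatti, Fogagnolo and Mazzieri~\cite{BFM} proved the resulting inequality for the area of {\em one} component of $\pa M$, on manifolds that carry a proper weak inverse mean curvature flow. Fogagnolo, Gatti and Pluda~\cite{FGP} treated continuous metrics, again for a connected horizon, under a Euclidean isoperimetric inequality. Two restrictions thus remain. The level set methods see a single black hole, and they need a hypothesis at infinity for the flow to exist. Bray's method sees all the black holes, but it relies on asymptotic flatness to follow the mass, to apply the positive mass theorem and to converge.

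In this paper we remove both restrictions for smooth metrics, and we also settle the equality case (Theorem~\ref{RPI}). The proof combines the two methods. We first show that, when the isoperimetric mass is finite, the scalar curvature condition by itself yields an inverse mean curvature flow whose sublevel sets have finite volume. It may fail to be proper, but it suffices to bound the Hawking mass, for $g$ and for its conformal changes. This bound replaces the positive mass theorem in a discrete version of Bray's flow. Instead of proving that the flow converges, we stop it and merge all the horizons into one, at a negligible cost in mass.

\subsection{Setting and preliminaries.}

All ambient manifolds are smooth, connected, orientable and $3$--dimensional, and their boundaries are compact. Throughout the paper, $(M,g)$ is complete, with one end, nonnegative scalar curvature and nonempty minimal boundary. We write $|F|$ and $P(F)$ for the volume and the perimeter of a set, and we omit the measures in the integrals. The isoperimetric mass is
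\[
\miso\,=\,\sup_{(\Omega_j)}\,\limsup_{j\to+\infty}\,\frac{2}{P(\Omega_j)}\Big(|\Omega_j|-\frac{P(\Omega_j)^{3/2}}{6\sqrt\pi}\Big)\,,
\]
where $(\Omega_j)$ runs over the exhaustions of $M$ by bounded smooth domains. Suppose that $\miso<+\infty$ and fix a real number $\mm>\miso$. Then there is a compact neighborhood $K_0$ of $\pa M$ such that
\begin{equation}\label{eq:sharp}
|F|\,\leq\,\frac{P(F)^{3/2}}{6\sqrt\pi}+\frac{\mm}{2}\,P(F)
\end{equation}
for all bounded smooth domains $F\supseteq K_0$. Cutting along distance spheres and smoothing, and enlarging $K_0$ slightly, we get~\eqref{eq:sharp} for all $F\supseteq K_0$ of finite volume and perimeter. In particular $|M|=+\infty$, as otherwise we could take $F=M$.

Let $(Y,h)$ be a complete manifold which, outside a compact set, is bi--Lipschitz to the end of $M$. We fill in its boundary components with handlebodies, whose open union we call $E_0$, and we extend $h$ smoothly to $\widehat Y=Y\cup E_0$. Perimeters are taken in $\widehat Y$. Applying~\eqref{eq:sharp} to the union of $F$ with a fixed compact set, we find
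\begin{equation}\label{eq:rough}
|F|\,\leq\,I(P(F))\,,\qquad I(x)=C\,(1+x^{3/2})\,,
\end{equation}
for every $F\subseteq\widehat Y$ of finite volume. Hence, if $\pa Y\neq\emptyset$, the {\em least enclosing area}
\[
A(Y,h)\,=\,\inf\big\{P(F)\,:\,F\supseteq E_0,\ |F|<+\infty\big\}
\]
is attained and positive. A manifold is called {\em simple} if every closed, connected, two--sided surface in its interior separates it. In a simple $Y$, such a surface bounds a unique bounded region of $\widehat Y$, its {\em inside}.

We need some linear potential theory on $Y$. For $\psi\in\mathscr{C}^\infty_c(Y)$, not necessarily zero on $\pa Y$, let $V(t)=|\{|\psi|>t\}|$. By~\eqref{eq:rough}, $P(\{|\psi|>t\})\geq c\,V(t)^{2/3}$ when $V(t)$ is large. Dividing by $V(t)^{2/3}$, integrating over $(\lambda,2\lambda)$ and using the coarea formula and the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:level}
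V(2\lambda)\,\leq\,C+C\lambda^{-6}\Big(\int_{\{\lambda<|\psi|<2\lambda\}}|\na\psi|^2\Big)^{3}.
\end{equation}
Together with the Poincar\'e inequality on compact domains, this shows that the completion $\DD$ of $\mathscr{C}_c^\infty(Y)$ in the norm $\|\na\psi\|_{L^2}$ is a space of functions, on which~\eqref{eq:level} still holds. So the Dirichlet and Neumann problems with compactly supported data are uniquely solvable in $\DD$, and their solutions obey the maximum principle.

Let $\PP$ be the space of smooth bounded $\psi\in\DD$ with $\Delta\psi\in L^1$. It contains the solutions just mentioned. The {\em flux at infinity} of $\psi\in\PP$ is
\[
a(\psi)\,=\,-\frac1{4\pi}\Big(\int_Y\Delta\psi+\int_{\pa Y}\pa_\nu\psi\Big)\,,
\]
where $\nu$ points into $Y$. It depends only on the end, and it equals $a$ for a Euclidean potential $a/|x|$. By approximation, for every bounded $\zeta\in\DD$,
\begin{equation}\label{eq:green}
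\int_Y\langle\na\psi,\na\zeta\rangle\,=\,-\int_Y\zeta\Delta\psi-\int_{\pa Y}\zeta\,\pa_\nu\psi\,,
\end{equation}
that is, $\zeta\na\psi$ has no flux at infinity. It follows that $\PP$ is an algebra with $a(\psi_1\psi_2)=0$, and that $\chi(\psi)\in\PP$ with $a(\chi(\psi))=\chi'(0)a(\psi)$ for smooth $\chi$ with $\chi(0)=0$. It also follows that $\PP$ and $a$ do not change when $h$ is replaced by $U^4h$, with $U-1\in\PP$ and $\inf U>0$. Taking a truncation of $\psi$ as $\zeta$ in~\eqref{eq:green}, and then using~\eqref{eq:level}, we get
\begin{equation}\label{eq:decay}
\int_{\{|\psi|<\lambda\}}|\na\psi|^2\leq C\lambda\,,\qquad|\{|\psi|>\lambda\}|\leq C\lambda^{-3}\,.
\end{equation}
Therefore
\begin{equation}\label{eq:decay2}
\psi\in L^4\,,\qquad\int_F|\psi|\leq C|F|^{2/3}\,,\qquad\int_F\psi^2\leq C|F|^{1/3}\qquad\text{for all $F\subseteq Y$.}
\end{equation}
We do not claim that $\psi\to0$ pointwise at infinity.

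\begin{definition}
A complete manifold $(Y,h)$ is {\em admissible} if, outside a compact set, it is identified with the end of $(M,U^4g)$, where $U-1\in\PP$ and $\inf U>0$. We then set
\[
m(h)\,=\,\mm+2a(U-1)\,.
\]
\end{definition}

By the rules above, if $\psi\in\PP$ and $\inf\psi>-1$, then $(1+\psi)^4h$ is again admissible and
\begin{equation}\label{eq:rule}
m\big((1+\psi)^4h\big)\,=\,m(h)+2a(\psi)\,.
\end{equation}
The number $m(h)$ need not bound the isoperimetric mass of $h$. It does bound its Hawking mass, and this is the main result of the section.

\begin{theorem}[Mass bound for connected boundaries]\label{thm:bound}
Assume that $M$ is simple. Let $(Y,h)$ be admissible and simple, with positive scalar curvature and connected boundary $\Sigma$. If $\kappa=16\pi-\int_\Sigma\HHH^2$ is nonnegative, then
\[
\frac{\kappa}{16\pi}\,\sqrt{\frac{A(Y,h)}{16\pi}}\,\leq\,m(h)\,.
\]
\end{theorem}

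The proof has four steps. In Subsection~\ref{sub:min} we construct minimal spheres around compact sets, which allow us to embed any compact part of $Y$ in a closed manifold of positive scalar curvature. In Subsection~\ref{sub:closed} we run the inverse mean curvature flow there, with a volume constraint that keeps it from jumping over the whole manifold. In Subsection~\ref{sub:limit} we pass to the limit and obtain a flow on $Y$. In Subsection~\ref{sub:proof} we test~\eqref{eq:sharp} on its sublevel sets. For $h=g$ and proper flows, a comparison of this kind was carried out in~\cite{BFM}.

\subsection{Minimal enclosures.}\label{sub:min}

Large spheres are not available as barriers. In their place we use the following fact, which goes back to Gromov and Lawson~\cite[Section~8]{GL}. We include a proof.

\begin{lemma}\label{lem:area}
In a manifold with $\RRR\geq0$, a connected, complete, two--sided stable minimal surface of finite area is compact.
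\end{lemma}

\begin{proof}
Let $(S,\gamma)$ be such a surface, and suppose that it is noncompact. By~\cite[Theorem~1]{FC}, there is a positive Jacobi field $e^\beta$ such that $\tilde\gamma=e^{2\beta}\gamma$ is complete. By the Gauss equation, the curvature of $\tilde\gamma$ is at least $|d\beta|^2_{\tilde\gamma}$. We work in the metric $\tilde\gamma$. Fix a ball $B$ of radius $1/2$ and a point $x$ at distance more than $2\ell$ from it.

Along a minimizing geodesic from $y\in B$ to $x$, the second variation gives $\int\dot\beta^2\phi^2\leq\int\dot\phi^2$. For $1\leq s\leq\ell$, choose $\phi(t)=\sqrt t$ on $[1,s]$, extended linearly to zero at $0$ and at $2s$. Then $\int_1^s t\dot\beta^2\,dt\leq2+\frac14\log s$, so $\beta(s)\leq\beta(1)+2+\frac12\log s$ by the Cauchy--Schwarz inequality. By Bishop's comparison, moving the points of $B$ a distance $s$ towards $x$ is almost everywhere injective, with Jacobian at least $1/2$. The image of $B$ thus has $\gamma$--area at least $c/s$, with $c$ independent of $\ell$. The images for $s=1,3,5,\dots$ are disjoint, so letting $\ell\to+\infty$ shows that the $\gamma$--area of $S$ is infinite.
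\end{proof}

In the rest of this section, $M$ is simple and $(Y,h)$ is admissible and simple.

\begin{lemma}\label{lem:hull}
{\rm(i)} Let $h'$ be a metric with $\RRR\geq0$ on $Y$, uniformly equivalent to $h$, and let $K\supseteq E_0$ be a nonempty compact set with smooth boundary. Among the sets of finite volume containing $K$ there is one, $\Omega$, of least $h'$--perimeter. Suppose that $\pa K$ is minimal or that $\Omega$ contains a neighborhood of $K$. Then $\Omega$ is bounded, its complement is connected, and $\pa\Omega$ is a closed stable minimal surface, which is connected if $K$ is.

{\rm(ii)} If $F\subseteq\widehat Y$ has finite perimeter, then $F$ or its complement has finite volume.
\end{lemma}

\begin{proof}
Consider first a set $G$ whose boundary is a smooth stable minimal surface of finite area. The components $S_i$ of $\pa G$ are compact by Lemma~\ref{lem:area}, and the union $W$ of their closed insides has finite volume by~\eqref{eq:rough}. Two points outside $W$ lie on the same side of each $S_i$. Hence $W$ contains either $G$ or its complement.

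(i) Minimizing sequences have bounded volume by~\eqref{eq:rough}, so $\Omega$ exists. Under either assumption, the regularity theory and the strong maximum principle show that $\pa\Omega$ is a smooth stable minimal surface. Thus $\Omega\subseteq W$, and $K$ is covered by finitely many closed insides, one for each of its components. Any two insides are nested or disjoint. The union of the maximal ones among those chosen is a competitor whose boundary lies in $\pa\Omega$, so it equals $\Omega$. The assertions follow.

(ii) The claim is unaffected by compact modifications and by bi--Lipschitz changes of metric, so we prove it for $(M,g)$. Minimize the perimeter among the sets $G\supseteq E_0$ with $|G\triangle F|<+\infty$. By~\eqref{eq:rough}, $|G\triangle F|$ is bounded along a minimizing sequence, so a minimizer exists. Its boundary is smooth, stable and minimal, and the first paragraph applies.
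\end{proof}

\begin{lemma}\label{lem:neck}
Let $v\in\PP$ be positive and let $K\subseteq\widehat Y$ be a compact connected smooth domain with $\overline{E_0}$ in its interior. There is $\ep_0>0$ with the following property. Suppose that $\omega$ is smooth, $v\leq\omega\leq v+\ep_0$, $\inf\omega>0$, and $h'=\omega^4h$ has $\RRR>0$. Then the set $\Omega$ of Lemma~\ref{lem:hull} is a bounded neighborhood of $K$, and $\pa\Omega$ is a stable minimal sphere.
\end{lemma}

\begin{proof}
By~\eqref{eq:decay}, the integral of $|\na v|$ over $\{\ep_0<v<2\ep_0\}$ is at most $C/\ep_0$. So some level $\{v=\lambda\}$ with $\lambda\in(\ep_0,2\ep_0)$ has $h$--area at most $C\ep_0^{-2}$, and hence $h'$--area at most $C\ep_0^2$. For small $\ep_0$, the set $\{v>\lambda\}\cup E_0$ is a competitor, so $P_{h'}(\Omega)\leq C\ep_0^2$.

Fix a compact connected smooth neighborhood $K'$ of $K$. On $K'\cap Y$, the function $\omega$ lies between two fixed positive constants. The relative isoperimetric inequality in $K'$ gives $|K'\setminus\Omega|\leq C\ep_0^3$. On the other hand, suppose that $x\in\pa K$ lies in the closure of the complement of $\Omega$. Comparison with $\Omega\cup B_\rho(x)$ gives the density estimate $|B_\rho(x)\setminus\Omega|\geq c\rho^3$, for $\rho\leq\rho_0$, with $c$ and $\rho_0$ independent of $\omega$. For small $\ep_0$ this is impossible, so Lemma~\ref{lem:hull} applies. As $\RRR>0$, the connected stable surface $\pa\Omega$ is a sphere.
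\end{proof}

We will use three gluing facts.

\smallskip
\noindent(G1) Let two manifolds with $\RRR>0$ be glued along isometric boundary components, whose exterior mean curvatures have nonnegative sum. Then the metric can be smoothed in an arbitrarily small neighborhood of the junction, keeping $\RRR>0$. See B\"ar and Hanke~\cite[Sections~3 and~4.4]{BH}.

\smallskip
\noindent(G2) A metric on $\mathbb{S}^2$ with Gauss curvature $\KKK$ and $\lambda_1(-\Delta+\KKK)>0$ is the boundary metric of a $3$--ball with $\RRR>0$ and minimal boundary. This covers stable minimal spheres in manifolds with $\RRR>0$. Indeed, by Mantoulidis and Schoen~\cite[Section~1]{MS}, the metric is joined to a round one by a path $\gamma_t$ with $\lambda_1>0$ and constant area form. If $u_t>0$ are the first eigenfunctions and $L$ is large, then $\gamma_t+L^2u_t^2dt^2$ has $\RRR>0$ and minimal slices. One attaches a round hemisphere by (G1).

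\smallskip
\noindent(G3) Gluing two simple manifolds along one boundary sphere gives a simple manifold. Indeed, after surgery along that sphere, a closed oriented surface is homologous to a sum of surfaces lying in the two pieces. So it has zero intersection number with every loop.

\subsection{The flow in a closed manifold.}\label{sub:closed}

From now on, $(Y,h)$ is as in Theorem~\ref{thm:bound}, so that $E_0$ is connected and $\pa E_0=\Sigma$. We recall the results of~\cite{HI} that we need. In a complete manifold with conical ends containing $\overline{E_0}$, there is a proper locally Lipschitz function $w\geq0$, vanishing on $E_0$, whose sublevel sets $E_t=\{w<t\}$, $t>0$, minimize
\[
J_w(F)\,=\,P(F)-\int_F|\na w|
\]
among bounded sets $F\supseteq E_0$. Any other solution has the same sublevel sets as long as they are bounded. Moreover, $|\na w|(x)$ is bounded in terms of the geometry of the metric and of $\Sigma$ near $x$ (Theorems~2.2 and~3.1 there).

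The sets $E_t$ are connected and outward minimizing, with $\mathscr{C}^{1,\alpha}$ boundary and $P(E_t)=ce^t\leq e^t|\Sigma|$. For almost every $t$, the weak mean curvature of $\pa E_t$ is $|\na w|$. For $t\geq0$, the interior of $\{w\leq t\}$ has least perimeter among the bounded sets containing $E_t$, and its boundary is the $\mathscr{C}^1$ limit of $\pa E_s$ as $s\downarrow t$ (Section~1 and Lemma~4.2 there). Finally, if the surfaces $\pa E_s$ are connected for $s\leq t$, and $\RRR\geq0$ on $E_t\setminus E_0$, then the Geroch Monotonicity Formula~5.8 and formula~(1.15) there give
\begin{equation}\label{eq:geroch}
\int_{\pa E_t}\HHH^2\,\leq\,16\pi-\kappa e^{-t/2}\,.
\end{equation}

Fix $T>1$, and set $\Lambda=e^T|\Sigma|$ and $V=I(2\Lambda)+1$. Let $B\subseteq\widehat Y$ be a compact domain with $|B|>10V$ that contains the $2V$--neighborhood of $E_0$. There is a compact connected smooth domain $D\supseteq B$ such that every set $F$ with perimeter at most $2\Lambda$ in the interior of $D$ satisfies
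\begin{equation}\label{eq:gap}
|F\cap B|<V\qquad\text{or}\qquad|B\setminus F|<V\,.
\end{equation}
Otherwise, counterexamples for an exhaustion of domains $D$ would subconverge to a set contradicting Lemma~\ref{lem:hull}(ii) and~\eqref{eq:rough}.

Let $v_0\in\PP$ be positive and superharmonic. Composing it with a smooth concave nondecreasing function, we get a superharmonic $v\in\PP$ with $0<v\leq1$ and $v=1$ on $D\cap Y$. Apply Lemma~\ref{lem:neck} with $K=D$ and $\omega=\ep_0+(1-\ep_0)v$. Cut along the resulting sphere and cap it off by (G1) and (G2). We obtain a closed manifold $N$ that contains $D$ isometrically, such that $N\setminus E_0$ is simple and has $\RRR>0$. We still denote its metric by $h$.

A set $F\subseteq N$ is called {\em small} if $|F\cap B|\leq5V$. By~\eqref{eq:gap}, a small set with $P(F)\leq2\Lambda$ satisfies $|F\cap B|<V$. A {\em chamber} is a small connected smooth open set $O\supseteq\overline{E_0}$, endowed with a complete metric $h'\geq h$ with conical ends. It is {\em adapted} to a compact set $C\subseteq O$ if $h'=h$ near $C$. Every compact set $C\supseteq\overline{E_0}$ with $|C\cap B|\leq4V$ has an adapted chamber. Conical modifications of this kind are also the basis of Xu's existence theorem~\cite{Xu}.

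Each chamber has its own flow $(E_t)$. We say that $\tau\in(0,T)$ is {\em good} if some chamber is adapted to the set $\overline{E_\tau}$ of its own flow, and $E_\tau$ has least $h$--perimeter among the small sets containing it.

\begin{lemma}\label{lem:good}
Let $\tau$ be good and $0<t\leq\tau$. Then $E_t$ is the same for all the chambers adapted to $\overline{E_\tau}$, and it satisfies~\eqref{eq:geroch}.
\end{lemma}

\begin{proof}
Let $u=\min\{w,\tau\}$, extended by $\tau$ to all of $N$. We claim that $E_t$ minimizes $J_u$ among all small sets $F\supseteq E_0$. If $P(F)>2\Lambda$, then $J_u(F)>\Lambda\geq J_u(E_t)$, because $\int|\na u|\leq\Lambda$ by the coarea formula. If $P(F)\leq2\Lambda$, then $F\cup E_\tau$ is small, so
\[
P(F\cap E_\tau)\,\leq\,P(F)+P(E_\tau)-P(F\cup E_\tau)\,\leq\,P(F)\,.
\]
Hence $J_u(F)\geq J_u(F\cap E_\tau)\geq J_u(E_t)$, as claimed. Chambers are small and their metrics dominate $h$, so $u$ is a weak solution in every chamber adapted to $\overline{E_\tau}$. The first assertion follows by uniqueness.

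Each component $G$ of $N\setminus\overline{E_t}$ has perimeter at most $\Lambda$. If $|G\cap B|<V$, then adding $\overline G$ to $E_t$ gives a small set with a lower value of $J_u$, which is impossible. So $|B\setminus G|<V$ by~\eqref{eq:gap}, and there is only one such component. Both sides of $\pa E_t$ are then connected. Since $N\setminus E_0$ is simple, $\pa E_t$ is connected, and~\eqref{eq:geroch} follows.
\end{proof}

\begin{lemma}\label{lem:long}
There are good times arbitrarily close to $T$.
\end{lemma}

\begin{proof}
Let $\tau_*$ be the supremum of the good times, or $0$ if there are none, and suppose that $\tau_*<T$. The flows associated with two good times agree up to the smaller one, by Lemma~\ref{lem:good} applied in a chamber adapted to both. So $E_*=E_0\cup\bigcup_{t<\tau_*}E_t$ is well defined. It is small, with $P(E_*)\leq\Lambda$.

We first control its closure. For $t<\tau_*$, the surfaces $\pa E_t$ have uniformly bounded area and Willmore energy. After embedding $N$ isometrically in a Euclidean space, Simon's inequality~\cite[Section~1]{Simon} gives
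\[
c\,\leq\,\delta^{-2}\,|\pa E_t\cap B_\delta(x)|+\int_{\pa E_t\cap B_\delta(x)}(1+\HHH^2)\qquad\text{for $x\in\pa E_t$.}
\]
Thus at most $C\delta^{-2}$ disjoint $\delta$--balls are centered on $\pa E_t$, and the $\delta$--neighborhood of $\pa E_t$ has volume at most $C\delta$, uniformly in $t$. For each $\delta>0$, the set $\overline{E_*}$ lies in the $\delta$--neighborhood of $E_t$ when $t$ is close to $\tau_*$. Hence $|\overline{E_*}\cap B|\leq V$.

Consider the small sets of least perimeter containing $E_*$. The union of two of them is small, by~\eqref{eq:gap}, and hence is another one. Let $E_+$ be the largest. The volume constraint is inactive, so $\pa E_+$ is a smooth minimal surface outside $\overline{E_*}$. Therefore $|\overline{E_+}\cap B|\leq2V$, and there is a chamber with $h'=h$ on an open neighborhood $W$ of $\overline{E_+}$. Its flow $w$ agrees with the previous ones before time $\tau_*$. The interior $G$ of $\{w\leq\tau_*\}$ is small, contains $E_*$, and satisfies $P(G)\leq P_{h'}(G)\leq P(E_+)$. Thus $G\subseteq E_+$ and $P(G)=P(E_+)$. It follows that, as $\tau\downarrow\tau_*$, the sets $E_\tau=\{w<\tau\}$ eventually lie in any given neighborhood of $\overline{E_+}$, and $P(E_\tau)\to P(E_+)$.

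Let $F_\tau$ be a small set of least perimeter containing $E_\tau$. Every $L^1$ limit of $F_\tau$ as $\tau\downarrow\tau_*$ is a small set of least perimeter containing $E_*$, so $|F_\tau\setminus E_+|\to0$. Away from $\overline{E_\tau}$, the set $F_\tau$ is locally perimeter minimizing. The density estimates then give $\overline{F_\tau}\subseteq W$ for $\tau$ close to $\tau_*$. As $E_\tau$ is outward minimizing in the chamber, $P(F_\tau)\geq P(E_\tau)$. So $\tau>\tau_*$ is good, a contradiction.
\end{proof}

\subsection{A flow with sublevel sets of finite volume.}\label{sub:limit}

Carry out the construction above with $T=j+1$, and let $w_j$ be the flow up to a good time larger than $j$. The corresponding numbers $V_j$ diverge. Given a compact set $C\subseteq Y$, for large $j$ we may take the chamber adapted to $C$ as well, by Lemma~\ref{lem:good}. So the functions $w_j$ satisfy locally uniform gradient bounds. By~\cite[Theorem~2.1]{HI}, a subsequence converges locally uniformly to a locally Lipschitz weak solution $w\geq0$ on $Y$, with $w=0$ on $\Sigma$.

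Let $d$ be the distance from $E_0$ and let $t<j$. Since $\{w_j<t\}\cap\{d<2V_j\}$ has volume less than $V_j$, some slice $\{w_j<t\}\cap\{d=\rho\}$ with $V_j<\rho<2V_j$ has area at most $1$. Cutting there, using~\eqref{eq:rough} and passing to the limit, we get
\begin{equation}\label{eq:vol}
|\{w<t\}|\,\leq\,I(e^t|\Sigma|+1)\,.
\end{equation}
By~\eqref{eq:geroch}, the coarea formula and lower semicontinuity, for $0<t_1<t_2$ we also have
\begin{equation}\label{eq:cube}
\int_{\{t_1<w<t_2\}}|\na w|^3\,\leq\,\int_{t_1}^{t_2}\big(16\pi-\kappa e^{-t/2}\big)\,dt\,.
\end{equation}

Set $Z=\{\na w=0\}$, and let $n=\na w/|\na w|$ outside $Z$ and $n=0$ on $Z$. As a weak solution, $w$ minimizes $u\mapsto\int|\na u|+u|\na w|$ under compactly supported variations. Taking one--sided derivatives, we find
\begin{equation}\label{eq:weak}
\Big|\int\langle n,\na\xi\rangle+\xi|\na w|\,\Big|\,\leq\,\int_Z|\na\xi|
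\end{equation}
for every Lipschitz $\xi$ with compact support in the interior of $Y$. This extends to $\xi=\theta(w)\zeta$, where $\theta$ is Lipschitz with compact support in $(0,+\infty)$, and $\zeta$ is smooth and bounded with $\na\zeta\in L^2$. Indeed, multiplying by a cut--off with gradient at most $1/\rho$ produces an error $O(1/\rho)$, by~\eqref{eq:vol}, and all the other terms are integrable.

For $\zeta=1$, inequality~\eqref{eq:weak} says that $|\{w=t\}|=4\pi r_0^2e^t$ for almost every $t>0$ and some constant $r_0$. The sets $\{w<t\}\cup E_0$ have finite volume, so $4\pi r_0^2\geq A(Y,h)>0$. Define
\[
r=r_0\,e^{w/2}\,,\qquad\mu=\frac{\kappa\,r_0}{32\pi}\,\geq\,\frac{\kappa}{16\pi}\sqrt{\frac{A(Y,h)}{16\pi}}\,.
\]
By~\eqref{eq:vol} and~\eqref{eq:cube}, for almost every $s>r_0$,
\begin{equation}\label{eq:r}
|\{r<s\}|=O(s^3)\,,\qquad|\{r=s\}|=4\pi s^2\,,\qquad\int_{\{r=s\}}|\na r|^2\leq4\pi s^2-8\pi\mu s\,.
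\end{equation}

\subsection{Proof of Theorem~\ref{thm:bound}.}\label{sub:proof}

We must show that $\mu\leq\mm+2a$, where $a=a(U-1)$. Let
\[
F_s=\{r<s\}\,,\qquad Q(s)=\int_{F_s}(1-|\na r|)^2\,.
\]
For $x\geq0$ we have $2(1-x)^2\leq(1-x)^2(2+x)=2-3x+x^3$. Integrate this with $x=|\na r|$. By the coarea formula and~\eqref{eq:r},
\begin{equation}\label{eq:lower}
|F_s|\,\geq\,\frac{4\pi}3s^3+2\pi\mu s^2+Q(s)-C\,.
\end{equation}

Choose $\psi\in\PP$ equal to $1-1/U$ outside a compact set. Then $a(\psi)=a$, and $g=(1-\psi)^4h$ on the end. Set $\Psi(s)=\int_{\{r=s\}}\psi$. By~\eqref{eq:decay2}, \eqref{eq:r} and H\"older's inequality,
\begin{equation}\label{eq:psi}
\int_{F_s}|\psi|=O(s^2)\,,\quad\int_{F_s}\psi^2=O(s)\,,\quad\int_{F_s}|\psi||\na r|=O(s^2)\,,\quad\int_{F_s}\psi^2|\na r|=O(s^{3/2})\,.
\end{equation}
So every interval $[S,2S]$ contains a set of levels $s$ of positive measure for which $\Psi(s)=O(s)$ and $\int_{\{r=s\}}\psi^2=O(s^{1/2})$. For large $s$, the set $F_s$ contains any given compact set, so it corresponds to a subset of $M$ containing $K_0$. At almost all of these levels, the $g$--volume and the $g$--perimeter of that subset are, respectively,
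\[
|F_s|-6\int_{F_s}\psi+O(s)\qquad\text{and}\qquad4\pi s^2-4\Psi(s)+O(s^{1/2})\,.
\]
Inserting them in~\eqref{eq:sharp} and using~\eqref{eq:lower}, we obtain
\begin{equation}\label{eq:key}
2\pi\mu s^2+Q(s)\,\leq\,2\pi\mm s^2+6\int_{F_s}\psi-2s\Psi(s)+O(s^{3/2})\,.
\end{equation}
The right hand side is $O(s^2)$. Since $Q$ is nondecreasing, it follows that $Q(s)=O(s^2)$ for all large $s$.

With this bound we can compute $\Psi$. Testing $\Delta\psi$ against functions of $r$, with the same cut--offs as before, shows that for almost every $s$
\[
\Phi(s)\,:=\int_{\{r=s\}}\langle n,\na\psi\rangle\,=\,\int_{F_s}\Delta\psi+\int_\Sigma\pa_\nu\psi\,=\,-4\pi a+o(1)\,.
\]
Take $\xi=\theta(r)\,r^{-2}\psi$ in~\eqref{eq:weak}, with $\theta$ compactly supported in $(r_0,+\infty)$. Writing $n=\na r+(1-|\na r|)\,n$, we get
\[
\Big|\int\big(\theta'(t)\Psi(t)+\theta(t)\Phi(t)\big)\,\frac{dt}{t^2}\,\Big|\,\leq\,\int\frac{|\theta(r)|}{r^2}\,\big|1-|\na r|\big|\,|\na\psi|\,.
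\]
Let $\theta$ jump from $0$ to $1$ at a Lebesgue point $s$ of $\Psi$, by approximation, and decrease linearly to $0$ on $[S,2S]$. By~\eqref{eq:psi}, the term with $\theta'$ on $[S,2S]$ is $O(1/S)$. Letting $S\to+\infty$, we find
\[
\Big|\frac{\Psi(s)}{s^2}+\int_s^{+\infty}\frac{\Phi(t)}{t^2}\,dt\,\Big|\,\leq\,\Big(\int_{\{r\geq s\}}|\na\psi|^2\Big)^{1/2}\Big(\int_{\{r\geq s\}}\frac{(1-|\na r|)^2}{r^4}\Big)^{1/2}=\,o(1/s)\,.
\]
Here the first factor tends to zero, and the second is $O(1/s)$, as one sees by summing the bound on $Q$ over dyadic shells. Thus $\Psi(s)=4\pi as+o(s)$ for almost every $s$. Consequently,
\[
\int_{F_s}\psi\,=\,\int_{r_0}^s\Psi(t)\,dt+\int_{F_s}\psi\,(1-|\na r|)\,=\,2\pi as^2+o(s^2)\,,
\]
because the last integral is $O(s^{1/2}Q(s)^{1/2})=O(s^{3/2})$. Dividing~\eqref{eq:key} by $2\pi s^2$ and letting $s\to+\infty$, we conclude that $\mu\leq\mm+6a-4a=m(h)$.\qed

\section{Proof of the Riemannian Penrose inequality for multiple black holes}

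We now combine Theorem~\ref{thm:bound} with Bray's method to prove our main result.

\begin{theorem}[Riemannian Penrose inequality without asymptotic assumptions]\label{RPI}
Let $(M,g)$ be a smooth, complete, connected, orientable Riemannian $3$--manifold with one end and with nonempty compact boundary, possibly disconnected. Assume that:
\begin{enumerate}
\item[(i)] The scalar curvature of $g$ is nonnegative.
\item[(ii)] The boundary is minimal, and every closed embedded minimal surface in $M$ is contained in $\pa M$.
\end{enumerate}
Then
\begin{equation}\label{eq:rpi}
\miso\,\geq\,\sqrt{\frac{|\pa M|}{16\pi}}\,.
\end{equation}
Equality holds if and only if $(M,g)$ is isometric to the exterior of the horizon in a spatial Schwarzschild manifold.
\end{theorem}

On an asymptotically flat end, the isoperimetric mass can be read from the metric coefficients. Under the assumptions above, $\miso=m_{\mathrm{ADM}}$ in case (a) below by~\cite[Theorem~1.4]{BFM}, which extends~\cite{JL}. The corresponding identities in cases (b) and (c) are proved in~\cite{BF}. This gives the following consequence.

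\begin{corollary}\label{cor}
Let $(M,g)$ be as in Theorem~\ref{RPI}, and suppose that the end has a chart of one of the following types, with $\tau>1/2$.
\begin{enumerate}
\item[(a)] $|g-\delta|+|x||\pa g|=O(|x|^{-\tau})$, and $m$ is the ADM mass.
\item[(b)] $|g-\delta|=O(|x|^{-\tau})$, and $m$ is the Mazurowski--Yao mass, as normalized in~\cite{BF}.
\item[(c)] $g=(1+2m/|x|)\,\delta+o(1/|x|)$ for some real number $m$.
\end{enumerate}
Then~\eqref{eq:intro} holds, with equality only for the Schwarzschild exterior.
\end{corollary}

\begin{remark}
The main theorem of~\cite{AMMO} is the inequality in case (a) for a connected boundary, with $\mathscr{C}^{1,\alpha}$ decay of order $\tau=1$ and $\Ric\geq-C|x|^{-2}g$. Orientability is automatic there, by~\cite[Lemma~4.1]{HI}. Bray's theorem~\cite{Bray} allows several components, but requires decay of the second derivatives of the metric. The inequalities of~\cite{BFM,BF} control only the largest component of $\pa M$. The result of~\cite{FGP} applies to continuous metrics, which we do not treat here.
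\end{remark}

\begin{proof}[Proof of Theorem~\ref{RPI}]
We may assume that $\miso<+\infty$, and we fix $\mm>\miso$ as in Section~1. We begin with the topology.

\begin{lemma}\label{lem:simple}
If $M$ is not simple, then its interior contains a closed, connected, two--sided, nonseparating minimal surface. This holds without the second half of assumption {\rm(ii)}.
\end{lemma}

\begin{proof}
Let $S$ be a closed oriented surface and $\gamma$ a loop in the interior of $M$, with intersection number one. Minimize the mass of the current $S+\pa f$ among the functions $f\in BV_{\mathrm{loc}}(\widehat M;\Z)$ with $f=0$ on $E_0$ and $|\{f\neq0\}|<+\infty$. Along a minimizing sequence the total variation of $f$ is bounded, and so is $|\{f\neq0\}|$, by~\eqref{eq:rough}. The Poincar\'e inequality gives local $L^1$ bounds, so a minimizer exists. Since $\pa M$ is minimal, the support of the minimizing current is a smooth two--sided stable minimal surface of finite area. Each of its components lies in $\pa M$ or in the interior, and is compact by Lemma~\ref{lem:area}. The intersection number with $\gamma$ is still one, so some interior component does not separate.
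\end{proof}

By (ii), then, $M$ is simple. By (ii) and Lemma~\ref{lem:hull}, $E_0$ is the only minimizer in the definition of $A(M,g)$, so $A(M,g)=|\pa M|$.

The next lemma is Bray's mass--capacity inequality~\cite{Bray} for the number $m(h)$. We use the reflection of Bunting and Masood-ul-Alam~\cite{BM}, as he does, but we attach a separate copy to each boundary component, so that the result is simple.

\begin{lemma}\label{lem:cap}
Let $(X,h)$ be admissible and simple, with $\RRR>0$ and nonempty stable minimal boundary. Let $v\in\PP$ be the harmonic function with $v=1$ on $\pa X$, and let $c=a(v)=\frac1{4\pi}\int_X|\na v|^2$. Then $c\leq m(h)$.
\end{lemma}

\begin{proof}
For small $\ep>0$, consider the metrics $h_\pm=\varphi_\pm^4h$, where
\[
\varphi_+=1-\frac{1-\ep}2\,v\,,\qquad\varphi_-=\ep+\frac{1-\ep}2\,v\,.
\]
Both have $\RRR>0$. On $\pa X$ they induce the same constant multiple of $h|_{\pa X}$. Their exterior mean curvatures on $\pa X$ are opposite, and that of $h_-$ is positive. Since $v/2\leq\varphi_-\leq v/2+\ep$, Lemma~\ref{lem:neck} gives a compact domain $X_-\subseteq(X,h_-)$ bounded by $\pa X$ and by a stable minimal sphere.

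The components $\Sigma_i$ of $\pa X$ are spheres with $\lambda_1(-\Delta+\KKK)>0$. For each $i$, take a copy of $X_-$ and cap off all its boundary components except $\Sigma_i$, by (G1) and (G2). Then glue this copy to $(X,h_+)$ along $\Sigma_i$, by (G1). The resulting manifold has no boundary and has $\RRR>0$. It is admissible, and simple by (G3). Since $\RRR>0$, a small geodesic sphere in it satisfies $\int\HHH^2<16\pi$. Applying Theorem~\ref{thm:bound} to the exterior of this sphere, and using~\eqref{eq:rule}, we get
\[
0\,\leq\,m(h_+)\,=\,m(h)-(1-\ep)\,c\,.
\]
We conclude by letting $\ep\to0$.
\end{proof}

We prove the inequality for all admissible metrics, since this will be needed in the equality case.

\begin{lemma}\label{lem:main}
Assume that $M$ is simple. If $(Y,h)$ is admissible and simple, with $\RRR\geq0$ and nonempty minimal boundary, then $\sqrt{A(Y,h)/16\pi}\leq m(h)$.
\end{lemma}

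\begin{proof}
A rapidly convergent sum of Neumann potentials of bump functions gives a positive $\psi\in\PP$ with $\Delta\psi<0$ in $Y$ and $\pa_\nu\psi=0$ on $\pa Y$. Replacing $h$ by $(1+\delta\psi)^4h$ does not decrease $A$, and it changes $m(h)$ by $O(\delta)$. So we may assume that $\RRR>0$.

\smallskip
{\em Step 1: the discrete conformal flow.} We use a version of Bray's approximation scheme, normalized at infinity. Fix $T>0$ and a large integer $n$, and let $\ep=T/n$. Let $\chi$ be smooth, concave and nondecreasing on $[0,1]$, with $\chi(0)=0$, $\chi'(0)=1+\ep/2$ and $\chi=1$ near $1$. Note that $\chi(x)\geq x$.

Start from $h_0=h$. Given $h_k$, let $\Omega_k$ attain $A_k=A(Y,h_k)$. Let $v_k$ and $c_k$ be as in Lemma~\ref{lem:cap}, for the exterior of $\Omega_k$ with the metric $h_k$, and set $v_k=1$ on $\Omega_k$. Define
\[
h_{k+1}\,=\,\big(1+\ep\chi(v_k)\big)^4\,h_k\,.
\]
The conformal factor is smooth, $h_k$--superharmonic and constant near $\overline{\Omega_k}$. By induction, $h_k$ is admissible, with $\RRR>0$ and minimal boundary. Moreover, $h_k=U_k^4h$, with $U_k$ superharmonic for $h$ and $1\leq U_k\leq(1+\ep)^k$. By~\eqref{eq:rule} and Lemma~\ref{lem:cap},
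\[
m(h_{k+1})\,=\,m(h_k)+2\ep\Big(1+\frac\ep2\Big)c_k\,\leq\,(1+\ep)^2\,m(h_k)\,,
\]
and therefore
\begin{equation}\label{eq:mass}
c_k\,\leq\,m(h_k)\,\leq\,(1+\ep)^{2k}\,m(h)\,.
\end{equation}

We can choose the sets $\Omega_k$ to be increasing. Indeed, let $F$ attain $A_{k+1}$, and write $P_k$ for the $h_k$--perimeter. Since $h_{k+1}$ is a constant multiple of $h_k$ near $\overline{\Omega_k}$, we have $P_{k+1}(F\cap\Omega_k)\geq P_{k+1}(\Omega_k)$. Hence $P_{k+1}(F\cup\Omega_k)\leq P_{k+1}(F)$.

\smallskip
{\em Step 2: the loss of area.} Let $L_k=\int_{\pa\Omega_{k+1}}(1-v_k)$, computed in the metric $h_{k+1}$. Since $(1+\ep\chi(v_k))^{-4}\leq(1+\ep)^{-4}+4\ep(1-v_k)$, we have
\[
A_k\,\leq\,P_k(\Omega_{k+1})\,\leq\,(1+\ep)^{-4}A_{k+1}+4\ep L_k\,.
\]
For almost every $s\in(0,1)$, comparison of $\Omega_{k+1}$ with $\Omega_{k+1}\cap\{v_k>s\}$ shows that the $h_{k+1}$--area of $\pa\Omega_{k+1}\cap\{v_k<s\}$ is at most that of $\Omega_{k+1}\cap\{v_k=s\}$. Integrating in $s$, we get for $k<n$
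\[
L_k\,\leq\,\int_{\Omega_{k+1}\setminus\Omega_k}|\na v_k|\,\leq\,C_T\,c_k^{1/2}\,|\Omega_{k+1}\setminus\Omega_k|_h^{1/2}\,.
\]
Here and below, $C_T$ is independent of $n$. The numbers $c_k$ are bounded by~\eqref{eq:mass}. Also $P_0(\Omega_n)\leq A_n\leq e^{4T}A_0$, so $|\Omega_n|_h\leq C_T$ by~\eqref{eq:rough}. The Cauchy--Schwarz inequality gives $\sum_{k<n}L_k\leq C_T\sqrt n$, and thus
\begin{equation}\label{eq:area}
(1+\ep)^{-4n}A_n\,\geq\,A_0-C_T/\sqrt n\,.
\end{equation}

\smallskip
{\em Step 3: merging the horizons.} Fix a positive $h$--superharmonic function $v\in\PP$ and a compact connected smooth domain $K$ with $\overline{E_0}$ in its interior. Let $\ep_0$ be given by Lemma~\ref{lem:neck}. None of these choices depends on $T$ or $n$. Set
\[
\lambda=\frac{(1+\ep)^n}{\ep_0}\,,\qquad h'=(U_n+\lambda v)^4\,h\,.
\]
The metric $h'$ is admissible and has $\RRR>0$. The function $\omega=v+U_n/\lambda$ satisfies the assumptions of Lemma~\ref{lem:neck}, and $h'=\lambda^4\omega^4h$. So the least $h'$--perimeter enclosure of $K$ is bounded by a single minimal sphere. Its area is at least $A_n$, because $h'\geq h_n$, and it equals the least enclosing area of its exterior. Theorem~\ref{thm:bound}, applied to that exterior with $\kappa=16\pi$, yields
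\[
\sqrt{\frac{A_n}{16\pi}}\,\leq\,m(h')\,=\,m(h_n)+2\lambda\,a(v)\,.
\]
Divide by $(1+\ep)^{2n}$, use~\eqref{eq:mass} and~\eqref{eq:area}, and let $n\to+\infty$. We obtain
\[
\sqrt{\frac{A_0}{16\pi}}\,\leq\,m(h)+\frac{2a(v)}{\ep_0}\,e^{-T}\,.
\]
The lemma follows by letting $T\to+\infty$.
\end{proof}

Inequality~\eqref{eq:rpi} is Lemma~\ref{lem:main} for $(Y,h)=(M,g)$, in the limit $\mm\downarrow\miso$. It is an equality for the Schwarzschild exterior, where $\miso=m_{\mathrm{ADM}}$.

Conversely, suppose that $\miso=m$ and $|\pa M|=16\pi m^2$. As is classical for mass minimizers (compare~\cite{Cor}), we show that $g$ is static. Let $\zeta\in\PP$ be the harmonic function with $\pa_\nu\zeta=-1/(4m)$ on $\pa M$, and set $f=1-\zeta$. Let $k$ be a smooth symmetric $2$--tensor and $\eta\geq0$ a smooth function, both compactly supported in the interior of $M$, with $\eta>0$ on the support of $k$. Denote by $D\RRR$ the linearization of the scalar curvature at $g$. Set $\sigma=\eta-D\RRR(k)$, and let $\psi\in\PP$ solve $-8\Delta\psi=\sigma$ with $\pa_\nu\psi=0$. Consider the metrics
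\[
h_s\,=\,(1+s\psi)^4(g+sk)\,.
\]
They are admissible, with minimal boundary, and
\[
(1+s\psi)^5\,\RRR_{h_s}\,=\,(1+s\psi)\,\RRR_g+s\eta+O(s^2)\,,
\]
where the error is supported in the support of $k$. Hence $\RRR_{h_s}\geq0$ for small $s>0$. Since $a(\psi)=\frac1{32\pi}\int\sigma$, Lemma~\ref{lem:main} gives, as $\mm\downarrow m$,
\[
A(M,h_s)\,\leq\,16\pi\big(m+2sa(\psi)\big)^2\,=\,|\pa M|+2ms\int_M\sigma+O(s^2)\,.
\]

As $s\to0$, the sets attaining $A(M,h_s)$ converge locally in $L^1$ to $E_0$, the unique minimizer for $g$, and their $g$--perimeters converge to $|\pa M|$. So their boundary measures converge to that of $\pa M$ against bounded continuous functions. Since their $g$--perimeters are at least $|\pa M|$, and $k$ vanishes near $\pa M$, we get
\[
A(M,h_s)\,\geq\,|\pa M|+4s\int_{\pa M}\psi-o(s)\,=\,|\pa M|+2ms\int_M\sigma\zeta-o(s)\,,
\]
where the equality comes from~\eqref{eq:green}. Comparing the two bounds, we find
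\[
\int_Mf\,\big(\eta-D\RRR(k)\big)\,\geq\,0\,.
\]
Taking $k=0$ shows that $f\geq0$, so $0<f<1$ in the interior, by the maximum principle. Letting $\eta\to0$ and changing the sign of $k$ shows that $\int f\,D\RRR(k)=0$ for all $k$. As $f$ is harmonic, this means that
\[
\na\na f=f\,\Ric\,,\qquad\Delta f=0\,.
\]

Next, $f$ vanishes on $\pa M$, by an argument of Galloway~\cite{Gal}. On any surface $S$ with unit normal $\nu$, the static equations give
\[
\Delta_Sf+\Ric(\nu,\nu)f\,=\,-\HHH\,\pa_\nu f\,.
\]
On each component of $\pa M$, the strong maximum principle then gives $f\equiv0$ or $f>0$. In the second case, move that component into $M$ with normal speed $f$. Its mean curvature satisfies $\pa_t\HHH=\HHH\,\pa_\nu f-|\mathrm{II}|^2f$, so $\HHH\leq0$ for small $t$, and the area does not increase. This contradicts the uniqueness of the minimizer $E_0$.

Thus $(M,g,f)$ is a static vacuum solution, smooth up to the compact horizon $\{f=0\}=\pa M$ and complete away from it. By~\cite[Theorem~0.3]{And}, an end of such a solution is asymptotically flat if $f$ is bounded, $f$ stays away from zero along a divergent sequence, and the outward flux of $\na\log f$ at infinity is nonzero. Here $f\leq1$, and $f$ is bounded away from zero outside any neighborhood of $\pa M$, by the maximum principle. The flux equals $4\pi a(\zeta)=|\pa M|/(4m)>0$. Hence $(M,g,f)$ is asymptotically flat. By the black hole uniqueness theorem of Bunting and Masood-ul-Alam~\cite{BM}, which allows disconnected horizons, it is a Schwarzschild exterior.
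\end{proof}

\begin{remark}
If other closed minimal surfaces are allowed, one still has
\[
\miso\,\geq\,\sqrt{\frac{A(M,g)}{16\pi}}\,,
\]
provided that the first Betti number $b_1(M)$ is finite. Indeed, cutting $M$ along the surface given by Lemma~\ref{lem:simple} preserves $\miso$ and does not decrease $A$. After at most $b_1(M)$ cuts the manifold is simple, and Lemma~\ref{lem:main} applies.

The finiteness of $b_1(M)$ cannot be dropped. Take a periodic connected sum of round spheres with $\RRR>0$, modeled on the Cayley graph of a hyperbolic surface group, and replace one of the spheres by a hemisphere. This manifold is complete, with one end and minimal boundary. It has bounded geometry and is quasi--isometric to a nonamenable graph, so its large domains satisfy $|\Omega|\leq CP(\Omega)$ by~\cite{Kanai}. Hence $\miso=-\infty$.
\end{remark}

\end{document}
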